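\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conj}{{\bf Conjecture}}
\newtheorem*{thma}{{\bf Theorem A}}
\newtheorem*{thmb}{{\bf Theorem B}}
\newtheorem*{thmc}{{\bf Theorem C}}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F_2}
\newcommand{\A}{\mathcal A}
\newcommand{\UU}{\mathbb U}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sq}{{\rm Sq}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\St}{{\rm St}}
\newcommand{\Det}{{\rm Det}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}

\title[Parabolic invariants and the squaring operation]
{Parabolic invariants and the squaring operation on the cohomology
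of the Steenrod algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hung's conjecture that $\Sq^0$ is eventually an isomorphism
on each line $\Ext^{s,*}_{\A}(\F,\F)$ of the cohomology of the mod~$2$
Steenrod algebra. We also show that each line has bounded dimension in
all internal degrees, and that it is spanned by decomposables and
finitely many $\Sq^0$-families. With the help of the Steinberg module,
we deduce that the Lannes-Zarati homomorphism vanishes on $\Ext^{s,t}$
when the odd part of $t$ is at least $3s\cdot 2^{3s}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\A$ be the mod $2$ Steenrod algebra, and let
$\Ext^{s,t}=\Ext^{s,t}_{\A}(\F,\F)$ be the $E_2$-term of the Adams
spectral sequence for the sphere. The line $\Ext^{s,*}$ is known in all
internal degrees for $s\leq 5$, by the work of Adams \cite{Ad}, Wang
\cite{Wa}, Lin \cite{Li} and Chen \cite{Ch}. The answers are expressed
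through the ring endomorphism
\[
\Sq^0:\Ext^{s,t}\longrightarrow \Ext^{s,2t},
\]
which is induced by squaring in the dual algebra $\A_*$ (cf.
\cite{Ma}). A sequence $x,\Sq^0x,(\Sq^0)^2x,\ldots$ is called an
$\Sq^0$-family. For example, the indecomposables with $s\leq 3$ form
the two families $h_i$ and $c_i$.

The operation $\Sq^0$ is neither injective nor surjective: it kills
$h_0^4$, and $g\in\Ext^{4,24}$ is not in its image. Palmieri \cite{Pa}
showed that it is injective for $s\leq3$ and found its kernel for
$s=4$. In 2005, Hung \cite{H3} proposed that it is eventually an
isomorphism in the following sense.

\begin{conj}[Hung]
For each $s$ there is a number $N(s)$ such that, for all $i\geq N(s)$,
$\Sq^0$ maps $(\Sq^0)^i\,\Ext^{s,*}$ isomorphically onto
$(\Sq^0)^{i+1}\,\Ext^{s,*}$.
\end{conj}

The conjecture was modelled on the space
$\F\otimes_{\A}\F[x_1,\ldots,x_s]$, where more is known. Write
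$\alpha(n)$ for the number of ones in the binary expansion of
$n\geq0$. Wood \cite{Wo} proved that this space vanishes in degree
$t-s$ if $\alpha(t)>s$. Carlisle and Wood \cite{CW} proved that its
dimension is bounded independently of the degree. Hung \cite{H3} proved
that Kameko's analogue of $\Sq^0$ becomes an isomorphism after $s-2$
iterations. These facts do not carry over to $\Ext^{s,*}$, because
Singer's transfer \cite{Si}, which relates the two, is not surjective
\cite{BHH,H3}. To our knowledge, the conjecture has been open beyond
the lines which have been computed.

\subsection{}
We prove the conjecture for every $s$, with a bound linear in $s$.

\begin{thma}
Let $s,t\geq1$. The map $\Sq^0:\Ext^{s,t}\to\Ext^{s,2t}$ is injective
if $\alpha(t-1)\geq 2s-3$, and bijective if $\alpha(t-1)\geq 2s-1$.
\end{thma}

If $2^k$ divides $t$, then $\alpha(t-1)\geq k$. So Hung's conjecture
holds with $N(s)=2s-3$ for $s\geq2$. The second assertion goes further
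than the conjecture, as it concerns the whole group $\Ext^{s,2t}$ and
not only the image of $\Sq^0$. The next theorem describes how
$\Ext^{s,t}$ depends on the other binary digits of $t$.

\begin{thmb}
(1) If $\alpha(t)>2s$, then $\Ext^{s,t}=0$.

(2) Let $m\geq 0$ and $0\leq t<2^m$, and let $w$ be a positive multiple
of $2^{m+2s+1}$. Then multiplication is an isomorphism
\[
\bigoplus_{a=0}^{s}\Ext^{a,t}\otimes\Ext^{s-a,w}
\xrightarrow{\ \cong\ }\Ext^{s,t+w}.
\]
\end{thmb}

Theorem~B is the case of trivial coefficients in
Theorems~\ref{thm:digits} and~\ref{thm:product}. By Theorems~A and~B,
the whole line $\Ext^{s,*}$ is determined by the finitely many groups
$\Ext^{a,t}$ with $a\leq s$ and $t<2^{4s^2+2s}$. In particular, the line
is spanned by decomposables and finitely many $\Sq^0$-families, and
$\dim\Ext^{s,t}$ is bounded in terms of $s$ alone; see
Corollary~\ref{cor:finite}.

\subsection{}
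Let $D_s=\F[x_1,\ldots,x_s]^{GL_s(\F)}$ be the algebra of Dickson
invariants. Lannes and Zarati \cite{LZ} constructed a homomorphism
\[
\varphi_s:\Ext^{s,t}\longrightarrow(\F\otimes_{\A}D_s)^*_{t-s},
\]
which is an algebraic model of the Hurewicz map for $Q_0S^0$. The
algebraic conjecture on spherical classes \cite{H1} asserts that
$\varphi_s=0$ for $t>s\geq3$. It is known for $s=3,4,5$
\cite{H1,H2,HQT}, on decomposables \cite{HP}, and on the image of
Singer's transfer \cite{HN}. Combining Theorem~A with the projectivity
of the Steinberg module, we obtain a partial result valid for all $s$.

\begin{thmc}
(1) Let $s\geq1$. If the odd part of $t$ is at least $3s\cdot2^{3s}$,
then $\varphi_s$ vanishes on $\Ext^{s,t}$.

(2) If $\varphi_s$ vanishes on $\Ext^{s,t}$ for $s<t<3s\cdot 2^{5s}$,
then it vanishes for all $t>s$.
\end{thmc}

\subsection{}
Our method resembles that of Wan and Wang \cite{WW}, who, building on
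Mui, Minh-T\`ung and Kuhn-Mitchell \cite{KM}, found the invariants of a
parabolic subgroup in
$S^\bullet(V)\otimes\wedge^\bullet(V)\otimes\Det^k$. They first take
the invariants of a normal subgroup containing the unipotent radical.
The remaining torus then selects among these by a congruence. Finally
they apply the result to the Steinberg module, using its projectivity.

We work with cohomology in place of invariants, and we
do not need their formulas. The group scheme ${\rm Spec}\,\A_*$ lies in
the parabolic subgroup stabilizing a line, and its Frobenius map is the
projection to the Levi factor. Taking cohomology for the kernel
replaces one polynomial representation by others, and a congruence
modulo $2$ reads off one binary digit of $t$. The main point is that a
numerical complexity drops as the digits are read
(Lemma~\ref{lem:drop}).

Several ingredients are due to others. The spectral sequence
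\eqref{eq:ss} is a Cartan-Eilenberg spectral sequence familiar from the
work of Novikov and Miller (cf. \cite[\S4.4]{R1}). The passage from
strict polynomial functors to modules over $\A$ was studied by Hai
\cite{Ha}. The use of the Steinberg module to produce finite
$\A$-modules with sparse cohomology goes back to Mitchell \cite{Mi},
and our modules $Z_n$ are close to those of J.~Smith (cf.
\cite[Appendix~C]{R2}).

\subsection{}
Section~\ref{sec:parabolic} sets up the descent along the parabolic
subgroup. Theorems~A and~B and their consequences are established in
Section~\ref{sec:main}. The Steinberg module enters in
Section~\ref{sec:St}, where we prove Theorem~C.

\section{The Steenrod algebra and parabolic invariants}
\label{sec:parabolic}

We begin by recalling the description of $\A_*$ by a matrix group. We
then compute the cohomology of its Frobenius kernel with coefficients in
a polynomial representation. All vector spaces and group schemes are
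over $\F$, and a module for a group scheme means a comodule over its
coordinate ring. Our reference for these is \cite{Ja}.

\subsection{The group scheme of Milnor.}
Let $V$ be the graded vector space with basis $v_0,v_1,v_2,\ldots$,
where $\deg v_i=2^i$. Let $\UU$ be the affine group scheme of upper
unitriangular matrices $g=(g_{ij})_{i,j\geq0}$. It acts on $V$ by
$gv_j=\sum_{i\leq j}g_{ij}v_i$. We put $\deg g_{ij}=2^j-2^i$, so that
the coaction preserves degrees. Define
\[
U=\{g\in\UU\mid g_{i+1,j+1}=g_{ij}^2\text{ for all }i,j\}.
\]
The ring $\F[U]$ is polynomial on the entries $\zeta_j=g_{0j}$,
$j\geq1$, with coproduct
$\zeta_j\mapsto\sum_i\zeta_i\otimes\zeta_{j-i}^{2^i}$. By Milnor
\cite{Mil} we have $\F[U]=\A_*$, the $\zeta_j$ being the conjugates of
his generators $\xi_j$.

All $U$-modules will be graded. We write $H^{s,t}(U,M)$ for the part of
$H^s(U,M)$ of degree $t$, so that $H^{s,t}(U,\F)=\Ext^{s,t}$. We write
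$M\sh{k}$ for $M$ with all degrees raised by $k$.

The Frobenius map $\Fr:U\to U$ squares the entries of a matrix. By the
definition of $U$, this is the same as deleting the row and the column
with index $0$. Let $E$ be its kernel, so that
\[
\F[E]=\F[\zeta_1,\zeta_2,\ldots]/(\zeta_1^2,\zeta_2^2,\ldots),
\qquad \Fr:U/E\xrightarrow{\ \cong\ }U.
\]
Let $\Phi M$ be the pullback of $M$ along $\Fr$, with degrees doubled.
There is a natural map
$\Fr^*:H^{s,t}(U,M)\to H^{s,2t}(U,\Phi M)$, which is $\Sq^0$ when
$M=\F$. We have a spectral sequence (cf. \cite[I.6.6]{Ja})
\begin{equation}\label{eq:ss}
H^{i,t}\big(U/E,H^r(E,M)\big)\Longrightarrow H^{i+r,t}(U,M),
\end{equation}
whose edge map from the row $r=0$ is inflation. Its terms will be
evaluated by
\begin{equation}\label{eq:halve}
H^{i,t}\big(U/E,(\Phi M)\sh{k}\big)=
\begin{cases}
H^{i,(t-k)/2}(U,M),&\text{if } t\equiv k \pmod 2,\\
0,&\text{otherwise.}
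\end{cases}
\end{equation}

\subsection{The cohomology of $E$ in polynomial representations.}
By a \emph{functor of degree $b$} we mean a homogeneous strict
polynomial functor of degree $b$ on finite-dimensional vector spaces
\cite{FS}. Examples are the symmetric power $S^b$ and the exterior power
$\wedge^b$. These functors form an abelian category. If $\dim X\geq b$,
evaluation on $X$ is an equivalence with the category of
finite-dimensional polynomial $GL(X)$-modules of degree $b$
\cite[Theorem~3.2]{FS}.

For a functor $G$ of degree $b$, we define $G(V)$ as the union of the
values of $G$ on the finite-dimensional subspaces of $V$. It is a
$\UU$-module concentrated in degrees $\geq b$. The same is true of its
cobar complex, and so
\begin{equation}\label{eq:conn}
H^{*,t}(U,G(V))=0\qquad\text{for }t<b.
\end{equation}
The Frobenius twist $G^{(1)}$, of degree $2b$, satisfies
$G^{(1)}(V)=\Phi G(V)$ as a $U$-module.

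For a vector space $X$, the weights of the torus which scales $v_0$
give a decomposition
\[
G(\F v_0\oplus X)=\bigoplus_{e=0}^bG^{[e]}(X),
\]
where $G^{[e]}$ is a functor of degree $b-e$. We set $G^{[e]}=0$ for
other $e$. Choose a basis $x_1,x_2,\ldots$ of $X$. Let $\mathsf e_{ij}$
be the matrix units of $\mathfrak{gl}(\F v_0\oplus X)$, with the index
$0$ referring to $v_0$. Define
\begin{equation}\label{eq:koszul}
\begin{split}
d:S^r(X)\otimes G^{[e]}(X)&\longrightarrow
S^{r+1}(X)\otimes G^{[e+1]}(X),\\
f\otimes z&\longmapsto\sum_{j\geq1} x_jf\otimes\mathsf e_{0j}z.
\end{split}
\end{equation}
The $\mathsf e_{0j}$ form the basis of $\Hom(X,\F v_0)$ dual to the
$x_j$. Hence $d$ is independent of the basis and is a morphism of
functors. The operators $\mathsf e_{0j}$ commute and have square zero,
so $d^2=0$. Let $G^{r,e}$ be the cohomology of $d$ at
$S^r\otimes G^{[e]}$. It is a functor of degree $b+r-e$.

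\begin{prop}\label{prop:descent}
Let $G$ be a functor of degree $b$. The $U/E$-module $H^r(E,G(V))$ has a
finite filtration with quotients
\[
\big(\Phi G^{r,e}(V)\big)\sh{e-r},\qquad 0\leq e\leq b.
\]
In particular, $H^r(E,\F)=\big(\Phi S^r(V)\big)\sh{-r}$.
\end{prop}

\begin{proof}
Let $V'$ be the span of $v_1,v_2,\ldots$. We have $\UU=R\rtimes\UU'$,
where $R=\Hom(V',\F v_0)$ is the unipotent radical of the stabilizer of
$\F v_0$, and $\UU'$ is the unitriangular group of $V'$. Let $\Gm$ scale
$v_0$, and put $L=\Gm\times\UU'$ and $P=R\rtimes L$. The group $E$ is
the first Frobenius kernel of $R$, so it is normal in $P$. As $G(V)$ is
a $P$-module, the action of $U$ on $H^r(E,G(V))$ is the restriction of
an action of $P$.

The span of the coordinates $g_{0j}$ of $R$ is isomorphic to
$V'\sh{-1}$ as a graded $\UU'$-module, and $\Gm$ acts on it with weight
$-1$. The Koszul resolution
$\F\to S^\bullet(V'\sh{-1})\otimes\F[E]$ is a resolution by
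$E\rtimes L$-modules which are injective over $E$. Tensoring it with
$G(V)$ and taking $E$-invariants gives the complex \eqref{eq:koszul} for
$X=V'$. Therefore, as $L$-modules,
\[
H^r(E,G(V))=\bigoplus_{e=0}^bG^{r,e}(V')\sh{e-r},
\]
and the summand with index $e$ is the $\Gm$-weight space of weight
$e-r$.

The group $R$ acts as the identity plus terms which raise the
$\Gm$-weight. So the partial sums over the indices $\geq e$ are
$P$-submodules, and $\UU$ acts on the successive quotients through the
projection $\UU\to\UU'$. On $U$ this projection is $\Fr$, and it turns
$V'$ into $\Phi V$. Since $G^{r,e}(\Phi V)=\Phi G^{r,e}(V)$, the first
assertion follows. The second is the case of the constant functor
$G=\F$, for which $d=0$.
\end{proof}

\begin{cor}\label{cor:descent}
Let $G$ be a functor of degree $b$.

(1) If $H^{a,t}(U,G(V))\neq0$, then there are integers $0\leq r\leq a$,
$0\leq e\leq b$ and $t'$ such that
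\[
t=2t'+e-r,\qquad H^{a-r,t'}(U,G^{r,e}(V))\neq0.
\]

(2) If $H^{a,t}(U,\Phi G(V))\neq0$, then there are integers
$0\leq r\leq a$ and $t'$ such that
\[
t=2t'-r,\qquad H^{a-r,t'}\big(U,(S^r\otimes G)(V)\big)\neq0.
\]
\end{cor}

\begin{proof}
Part (1) follows from \eqref{eq:ss}, \eqref{eq:halve} and
Proposition~\ref{prop:descent}. Part (2) follows in the same way,
because $E$ acts trivially on $\Phi G(V)$ and hence
$H^r(E,\Phi G(V))=H^r(E,\F)\otimes\Phi G(V)$.
\end{proof}

\subsection{The functors $G^{r,e}$.}
We call a functor of degree $b$ \emph{exterior} if it is a direct sum,
possibly empty, of copies of $\wedge^b$. Every functor of degree $0$ or
$1$ is exterior.

\begin{lem}\label{lem:functors}
Let $G$ be a functor of degree $b$.

(1) If $G$ is exterior, then $G^{1,0}$ and $G^{0,1}$ are exterior, and
$G^{r,e}=0$ for $e\geq2$. Moreover $G^{0,0}=G$ if $b=0$, and
$G^{0,0}=0$ if $b\geq1$.

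(2) If $G^{0,0}\neq0$, then $b$ is even and $G^{0,0}\cong\bar G^{(1)}$
for a functor $\bar G$ of degree $b/2$.
\end{lem}

\begin{proof}
(1) We may take $G=\wedge^b$. Then $G^{[0]}=\wedge^b$,
$G^{[1]}=\wedge^{b-1}$, and $G^{[e]}=0$ for $e\geq2$. Thus
$G^{0,1}=\wedge^{b-1}$. The map \eqref{eq:koszul} is the differential of
the Koszul complex
\[
0\to\wedge^n\to S^1\otimes\wedge^{n-1}\to S^2\otimes\wedge^{n-2}\to\cdots,
\]
which is exact for $n\geq1$. Taking $n=b+1$ gives
$G^{1,0}=\wedge^{b+1}$. Taking $n=b\geq1$ gives $G^{0,0}=0$.

(2) Let $z\in G^{0,0}(X)$. By definition $\mathsf e_{0j}z=0$ for all
$j\geq1$. Since $z$ has weight $0$ for the torus scaling $v_0$, and no
negative weight occurs, we also have $\mathsf e_{i0}z=0$ for all
$i\geq0$. For $i,j\geq1$, the identity
$\mathsf e_{ij}=[\mathsf e_{i0},\mathsf e_{0j}]+\delta_{ij}\mathsf e_{00}$
now gives $\mathsf e_{ij}z=0$.

So $\mathfrak{gl}(X)$, and with it the first Frobenius kernel of
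$GL(X)$, acts trivially on $G^{0,0}(X)$. Hence $G^{0,0}(X)$ is the
Frobenius twist of a rational $GL(X)$-module. The squares of the matrix
coefficients of that module are homogeneous polynomials of degree $b$.
Therefore $b$ is even and the module is polynomial of degree $b/2$. It
remains to take $\dim X\geq b$.
\end{proof}

Put $\epsilon(G)=0$ if $G$ is exterior and $\epsilon(G)=1$ otherwise.
For $a\geq0$ and a functor $G$ of degree $b$, define the complexity
\begin{equation}\label{eq:pi}
\pi(a,G)=2a+b+\epsilon(G).
\end{equation}

\begin{lem}\label{lem:drop}
Let $G$ be a functor of degree $b$, and let $0\leq r\leq a$ and
$0\leq e\leq b$.

(1) If $(r,e)\neq(0,0)$ and $G^{r,e}\neq0$, then
$\pi(a-r,G^{r,e})\leq\pi(a,G)-\max(1,e)$.

(2) We have $\pi(a,G^{0,0})\leq\pi(a,G)$.

(3) If $b\geq1$ and $G^{0,0}\cong\bar G^{(1)}\neq0$, then
$\pi(a-r,S^r\otimes\bar G)\leq\pi(a,G)-2$.
\end{lem}

\begin{proof}
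We have
\[
\pi(a,G)-\pi(a-r,G^{r,e})=r+e+\epsilon(G)-\epsilon(G^{r,e}).
\]
This gives (1) and (2) unless $G$ is exterior and $G^{r,e}$ is not. In
that case Lemma~\ref{lem:functors}~(1) shows that $e\leq1$ and
$r+e\geq2$. The difference is then at least $1=\max(1,e)$.

In (3), $G$ is not exterior by Lemma~\ref{lem:functors}~(1). The functor
$S^r\otimes\bar G$ has degree $b''=r+b/2\geq1$, and
\[
\pi(a,G)-\pi(a-r,S^r\otimes\bar G)=b''+1-\epsilon(S^r\otimes\bar G).
\]
This is at least $2$ if $b''\geq2$. If $b''=1$, then $S^r\otimes\bar G$
is exterior and the difference equals $2$.
\end{proof}

\section{The squaring operation and products in $\Ext^{s,t}$}
\label{sec:main}

\subsection{The binary digits of the internal degree.}
We shall use the elementary facts
\begin{equation}\label{eq:alpha}
\alpha(n+n')\leq\alpha(n)+\alpha(n'),\qquad
\alpha(2^ku-1)=k+\alpha(u-1)\quad(u\geq1).
\end{equation}

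\begin{thm}\label{thm:digits}
Let $G$ be a functor of degree $b$, and suppose that
$H^{a,t}(U,G(V))\neq0$. Then $t\geq b$, and
\begin{align}
\alpha(t)&\leq\pi(a,G),\label{eq:d0}\\
\alpha(t-c)&\leq\pi(a,G)-1\qquad\text{for }1\leq c\leq b.\label{eq:dc}
\end{align}
\end{thm}

\begin{proof}
The inequality $t\geq b$ is \eqref{eq:conn}. For the rest we use
induction on $\pi=\pi(a,G)$ and, for fixed $\pi$, induction on $t$.
Choose $r,e,t'$ as in Corollary~\ref{cor:descent}~(1).

\smallskip
\emph{Case 1: $(r,e)\neq(0,0)$.} Put $b'=b+r-e$ and
$\pi'=\pi(a-r,G^{r,e})$. By Lemma~\ref{lem:drop}~(1) we have
$\pi'\leq\pi-\max(1,e)$, so the theorem holds for the nonzero group
$H^{a-r,t'}(U,G^{r,e}(V))$. We shall show that $t\geq c$ and
$\alpha(t-c)\leq\pi-1$ for $1\leq c\leq\max(1,b)$. This contains
\eqref{eq:dc}, and the case $c=1$ implies \eqref{eq:d0}. Put $k=c+r-e$,
so that $t-c=2t'-k$.

Suppose that $k\geq1$, and let $c'=\lceil k/2\rceil$. We claim that
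$1\leq c'\leq b'$. If $b\geq1$, this holds because $k\leq b'$. If $b=0$,
then $e=0$, $b'=r\geq1$ and $k=r+1$, and it holds again. Now
$t-c=2(t'-c')+f$ with $f\in\{0,1\}$. By \eqref{eq:dc} for $t'$,
\[
\alpha(t-c)\leq\alpha(t'-c')+1\leq\pi'\leq\pi-1.
\]

Suppose that $k\leq0$. Then $0\leq-k\leq e-1$. By \eqref{eq:alpha} and
by \eqref{eq:d0} for $t'$,
\[
\alpha(t-c)\leq\alpha(t')+\alpha(-k)\leq\pi'+e-1\leq\pi-1.
\]

\smallskip
\emph{Case 2: $(r,e)=(0,0)$ and $b\geq1$.} Here $t=2t'$. By
Lemma~\ref{lem:functors}~(2) we have $G^{0,0}(V)\cong\Phi\bar G(V)$, so
that $H^{a,t'}(U,\Phi\bar G(V))\neq0$. By
Corollary~\ref{cor:descent}~(2), there are $0\leq r'\leq a$ and $t''$
such that
\[
t=4t''-2r',\qquad H^{a-r',t''}(U,G''(V))\neq0,
\]
where $G''=S^{r'}\otimes\bar G$ has degree $b''=r'+b/2$. By
Lemma~\ref{lem:drop}~(3) we have $\pi(a-r',G'')\leq\pi-2$.

Let $1\leq c\leq b$ and put $c''=\lceil(2r'+c)/4\rceil$. Since
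$1\leq 2r'+c\leq2b''$, we have $1\leq c''\leq b''$. Moreover
$t-c=4(t''-c'')+f$ with $0\leq f\leq3$. By \eqref{eq:dc} for $t''$,
\[
\alpha(t-c)\leq\alpha(t''-c'')+2\leq(\pi-3)+2=\pi-1.
\]
As before, the case $c=1$ gives \eqref{eq:d0}.

\smallskip
\emph{Case 3: $(r,e)=(0,0)$ and $b=0$.} Only \eqref{eq:d0} has to be
proved, and it is trivial for $t=0$. Otherwise $t'=t/2<t$ and
$G^{0,0}=G$. The induction on $t$ gives $\alpha(t)=\alpha(t')\leq\pi$.
\end{proof}

\subsection{The stability of $\Sq^0$.}
Theorem~A is now obtained by applying Theorem~\ref{thm:digits} to the
symmetric powers.

\begin{proof}[Proof of Theorem~A]
Consider \eqref{eq:ss} for $M=\F$ in internal degree $2t$. By
Proposition~\ref{prop:descent} and \eqref{eq:halve}, its term in row $r$
and total cohomological degree $n$ is zero for odd $r$. For even $r$ it
equals
\begin{equation}\label{eq:term}
H^{n-r,\,t+r/2}(U,S^r(V)).
\end{equation}
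The row $r=0$ is $\Ext^{*,t}$, and the edge map is $\Sq^0$.

Suppose that \eqref{eq:term} is nonzero for some even $r\geq2$. Then
$c=r/2+1$ lies between $1$ and $r$, and \eqref{eq:dc} gives
\[
\alpha(t-1)\leq\pi(n-r,S^r)-1\leq2n-r\leq2n-2.
\]
Thus, if $\alpha(t-1)\geq2n-1$, all terms of total degree $n$ outside
the row $r=0$ vanish.

For $n=s-1$, this shows that no differential hits $\Ext^{s,t}$. So
$\Sq^0$ is injective when $\alpha(t-1)\geq2s-3$. For $n=s$, it shows
that $\Sq^0$ is surjective when $\alpha(t-1)\geq2s-1$.
\end{proof}

\subsection{The factorization of $H^{*,t}(U,G(V))$.}
Fix an integer $u\geq1$, and let $Y=\bigoplus_{s}\Ext^{s,u}$, graded by
$s$. Since $u\geq1$, the space $Y$ is concentrated in degrees $s\geq1$.
For a $U$-module $M$ and integers $N\geq0$ and $t$, define
\[
\mu_{N,t}(M):H^{*,t}(U,M)\otimes Y\longrightarrow H^{*,t+2^Nu}(U,M),
\qquad x\otimes y\longmapsto x\cdot(\Sq^0)^Ny.
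\]
This map preserves the total cohomological degree.

We call a map of graded spaces an \emph{$a$-equivalence} if it is
bijective in degrees $\leq a$ and injective in degree $a+1$. Consider a
map between two long exact sequences of the form
\[
\cdots\to C_1^i\to C_2^i\to C_3^i\to C_1^{i+1}\to\cdots.
\]
By the five lemma, if it is an $a$-equivalence on $C_1$ and on $C_3$,
then it is one on $C_2$.

\begin{thm}\label{thm:product}
Let $G$ be a functor of degree $b$, and let $a,t,N\geq0$ satisfy
\[
\pi(a,G)\leq\alpha(u-1),\qquad 2t-b<2^N.
\]
Then $\mu_{N,t}(G(V))$ is an $a$-equivalence.
\end{thm}

\begin{proof}
Suppose first that $t<b$. The source is zero by \eqref{eq:conn}. The
number $c=t+1$ lies between $1$ and $b$, and by \eqref{eq:alpha}
\[
\alpha(t+2^Nu-c)=\alpha(2^Nu-1)\geq\alpha(u-1)\geq\pi(i,G)
\qquad(0\leq i\leq a).
\]
By \eqref{eq:dc}, the target is zero in all degrees $i\leq a$. So the
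theorem holds in this case.

Now let $t\geq b$. We use induction on $N$. If $N=0$, then
$t\leq2t-b<1$, so $t=b=0$. Then $G(V)$ is a trivial module in degree
$0$, and $\mu_{0,0}$ is the identity of $G(V)\otimes Y$.

Let $N\geq1$. Let $K$ be the complex of $E$-invariants in an injective
resolution of the $U$-module $G(V)$. It is a complex of $U/E$-modules
with cohomology $H^*(E,G(V))$, and its hypercohomology is
\[
\HH^*(U/E,K)=H^*(U,G(V)).
\]
Through $U/E\cong U$, regard $(\Sq^0)^{N-1}y$, for $y\in Y$, as a class
in $H^{*,2^Nu}(U/E,\F)$. Its inflation to $U$ is $(\Sq^0)^Ny$. For any
bounded below complex $C$ of $U/E$-modules, the Yoneda product with
these classes defines
\[
\nu(C):\HH^{*,t}(U/E,C)\otimes Y\longrightarrow\HH^{*,t+2^Nu}(U/E,C).
\]
The map $\nu$ is natural and commutes with connecting homomorphisms.
Since inflation is left adjoint to the derived functor of
$E$-invariants, we have $\nu(K)=\mu_{N,t}(G(V))$.

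By Proposition~\ref{prop:descent}, $K$ is obtained by finitely many
extensions, in the derived category, from the truncation $\tau_{>a}K$
and the modules
\[
C^{r,e}=\big(\Phi G^{r,e}(V)\big)\sh{e-r}
\qquad(0\leq r\leq a,\ 0\leq e\leq b),
\]
where $C^{r,e}$ is placed in cohomological degree $r$. So it is enough
to show that $\nu$ is an $a$-equivalence on each of these.

For $\tau_{>a}K$, the target of $\nu$ vanishes in degrees $\leq a$. The
source vanishes in degrees $\leq a+1$, because $Y$ lies in positive
degrees. Hence $\nu$ is an $a$-equivalence.

For $C^{r,e}$ we may assume that $G^{r,e}\neq0$. If $t-e+r$ is odd, both
sides vanish by \eqref{eq:halve}. Otherwise put $t'=(t-e+r)/2$. Then
\eqref{eq:halve} identifies $\nu(C^{r,e})$ with
$\mu_{N-1,t'}(G^{r,e}(V))$, shifted by $r$ in cohomological degree. We
have $t'\geq0$, since $t\geq b\geq e$. Also
\[
2t'-(b+r-e)=t-b\leq\tfrac12(2t-b)<2^{N-1}.
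\]
Finally $\pi(a-r,G^{r,e})\leq\pi(a,G)\leq\alpha(u-1)$, by
Lemma~\ref{lem:drop}~(1) and (2). By induction,
$\mu_{N-1,t'}(G^{r,e}(V))$ is an $(a-r)$-equivalence. Hence
$\nu(C^{r,e})$ is an $a$-equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The constant functor $G=\F$ has $\pi(s,G)=2s$, so (1) is \eqref{eq:d0}.
For (2), take $N=m+1$ and $u=w/2^N$. Then $2t<2^N$. Moreover $2^{2s}$
divides $u$, so $\alpha(u-1)\geq2s$. By Theorem~\ref{thm:product}, the
composite
\[
\bigoplus_a\Ext^{a,t}\otimes\Ext^{s-a,u}
\xrightarrow{1\otimes(\Sq^0)^N}
\bigoplus_a\Ext^{a,t}\otimes\Ext^{s-a,w}\longrightarrow\Ext^{s,t+w}
\]
is bijective. The first map is bijective by Theorem~A, the summands with
$a=s$ being zero. Hence so is the second.
\end{proof}

\subsection{The finiteness of the lines $\Ext^{s,*}$.}
A class is called decomposable if it is a sum of products of two classes
of positive cohomological degree.

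\begin{cor}\label{cor:finite}
Fix $s\geq1$.

(1) If the odd part of $t$ is at least $2^{4s^2}$, then every class in
$\Ext^{s,t}$ is decomposable.

(2) The line $\Ext^{s,*}$ is spanned by the decomposables and the
$\Sq^0$-families of the finitely many classes of internal degree less
than $2^{4s^2+2s}$.

(3) The number $\beta(s)=\sup_t\dim\Ext^{s,t}$ is finite.
\end{cor}

\begin{proof}
Let $\Ext^{s,t}\neq0$. By Theorem~B~(1), we have
$t=2^{i_1}+\cdots+2^{i_k}$ with $i_1<\cdots<i_k$ and $1\leq k\leq2s$.

Suppose that $i_{j+1}-i_j\geq2s+2$ for some $j$. Put
$t_0=2^{i_1}+\cdots+2^{i_j}$. Theorem~B~(2), with $m=i_j+1$, gives
\begin{equation}\label{eq:split}
\Ext^{s,t}\cong\bigoplus_{a=1}^{s-1}\Ext^{a,t_0}\otimes\Ext^{s-a,t-t_0}.
\end{equation}
The terms with $a=0$ and $a=s$ are absent because $t_0$ and $t-t_0$ are
positive. So all classes in $\Ext^{s,t}$ are decomposable.

If there is no such $j$, then $i_k-i_1\leq(2s-1)(2s+1)=4s^2-1$, and the
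odd part of $t$ is less than $2^{4s^2}$. This proves (1). If in addition
$t\geq2^{4s^2+2s}$, then $2^{2s}$ divides $t$. By Theorem~A,
$\Sq^0:\Ext^{s,t/2}\to\Ext^{s,t}$ is then bijective. Repeating this, we
see that a power of $\Sq^0$ identifies $\Ext^{s,t}$ with some
$\Ext^{s,t'}$ with $t'<2^{4s^2+2s}$. This proves (2).

Each group $\Ext^{s,t'}$ is finite-dimensional, and the dimension of
\eqref{eq:split} is at most $\sum_{a=1}^{s-1}\beta(a)\beta(s-a)$. So (3)
follows by induction on $s$.
\end{proof}

\begin{rem}
By Theorem~B~(2), the product $h_{i_1}\cdots h_{i_s}$ is nonzero when
the indices are far apart. So the bound $2s$ in Theorem~B~(1) cannot be
replaced by a number smaller than $s$.
\end{rem}

\section{The Steinberg module and the Lannes-Zarati homomorphism}
\label{sec:St}

This section is devoted to Theorem~C. The idea is to kill a class in
$\Ext^{s,t}$ by embedding $\F$ in a Steinberg module of small size.

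For $n\geq1$, let $V_n\subset V$ be the $U$-submodule spanned by
$v_0,\ldots,v_{n-1}$. Let $\St_n$ be the simple module of highest weight
$(n-1,\ldots,1,0)$ for the algebraic group $GL_n=GL(V_n)$. We need three
standard facts \cite[II.2.11, II.3.18, II.10.1--2]{Ja}.
\begin{itemize}
\item[(S1)] $\St_n$ has dimension $2^{n(n-1)/2}$, and it is projective
and injective over the first Frobenius kernel of $GL_n$.
\item[(S2)] The dual module is $\St_n^*\cong\St_n\otimes\Det^{1-n}$.
\item[(S3)] The sum of the weight spaces of $\St_n$ with first
coordinate $n-1$ is fixed by the unipotent radical of the stabilizer of
$\F v_0$. As a $GL_{n-1}$-module it is isomorphic to $\St_{n-1}$.
\end{itemize}
The highest weight of $\St_n^*$ is $(0,-1,\ldots,1-n)$. Its highest
weight vector is therefore a $U$-invariant of degree $-\gamma_n$, where
\[
\gamma_n=\sum_{i=0}^{n-1}i\,2^i=(n-2)2^n+2.
\]
Define the $U$-module $Z_n=\St_n^*\sh{\gamma_n}$, and put $Z_0=\F$. The
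highest weight vector gives an embedding $\F\subset Z_n$ in degree $0$.
By (S2), $Z_n$ is isomorphic to $\St_n$ up to a shift of degrees.

\begin{prop}\label{prop:St}
If $t\geq1$ and $n>s+\alpha(t-1)$, then $H^{s,t}(U,Z_n)=0$.
\end{prop}

\begin{proof}
Let $M$ be a $U$-module concentrated in degrees divisible by $2^n$, and
let $t$ be any integer. We claim that if
$H^{s,t}(U,Z_n\otimes M)\neq0$, then
\begin{equation}\label{eq:cong}
t+\sum_{l=0}^{n-1}r_l2^l\equiv0\pmod{2^n}
\end{equation}
for some integers $r_l\geq0$ with $\sum_l r_l\leq s$. The claim is
trivial for $n=0$, and we proceed by induction.

Let $n\geq1$, and let $E'$ be the kernel of $E\to GL(V_n)$. It is normal
in $U$, and its coordinates are the $\zeta_j$ with $j\geq n$. The
quotient $E/E'$ is a unipotent subgroup scheme of order $2^{n-1}$ in the
first Frobenius kernel of $GL_n$. By (S1), $Z_n$ is free over its group
algebra, and so
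\[
\dim Z_n^E=2^{n(n-1)/2-(n-1)}=\dim Z_{n-1}.
\]
Hence $Z_n^E$ is the subspace described in (S3). It contains the highest
weight vector, and $U$ acts on it through $\Fr$. Therefore
$Z_n^E\cong\Phi Z_{n-1}$.

The group $E$ acts trivially on $M$, because the operators dual to the
$\zeta_j$ have odd degree. It acts trivially on $H^r(E',\F)$, because it
is commutative. The freeness of $Z_n$ now shows that the spectral
sequence for $E'\subset E$ collapses to an isomorphism of $U$-modules
\[
H^r(E,Z_n\otimes M)\cong\Phi Z_{n-1}\otimes M\otimes H^r(E',\F).
\]
The ring $H^*(E',\F)$ is polynomial on one-dimensional classes of
internal degrees $2^j-1$, $j\geq n$. So the right side has the form
$\big(\Phi(Z_{n-1}\otimes M_r)\big)\sh{-r}$, where $M_r$ is concentrated
in degrees divisible by $2^{n-1}$. By \eqref{eq:ss} and
\eqref{eq:halve}, there is an $r_0\leq s$ such that $t+r_0$ is even and
\[
H^{s-r_0,(t+r_0)/2}(U,Z_{n-1}\otimes M_{r_0})\neq0.
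\]
The induction hypothesis gives \eqref{eq:cong}.

Now take $M=\F$ and $t\geq1$. If \eqref{eq:cong} holds, the last $n$
binary digits of $(t-1)+\sum_lr_l2^l$ are all equal to $1$. By
\eqref{eq:alpha}, this forces $n\leq\alpha(t-1)+s$.
\end{proof}

We recall the definition of $\varphi_s$ from \cite{LZ} (cf. \cite{H1}).
For a graded left $\A$-module $Q$, let $\Sigma Q$ be its suspension and
$\DD Q$ its largest unstable quotient. Let $\DD_s$ be the left derived
functors of $\DD$. If $X$ is unstable, then
$\Hom_\A(-,X)=\Hom_\A(\DD(-),X)$. Applying this to a free resolution of
$Q$ gives a map
\begin{equation}\label{eq:LZ}
\Ext^s_\A(Q,X)\longrightarrow\Hom_\A(\DD_sQ,X),
\end{equation}
natural in $X$. Lannes and Zarati proved that
$\DD_s(\Sigma^{1-s}\F)\cong\Sigma D_s$. The homomorphism $\varphi_s$ is
\eqref{eq:LZ} for $Q=\Sigma^{1-s}\F$ and $X=\Sigma^{t-s+1}\F$.

A finite-dimensional $U$-module $M$ is a right $\A_*$-comodule. Hence it
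defines a left $\A$-module $M^\natural$, in which the degrees of $M$ are
replaced by their negatives. The bar and cobar complexes give a natural
identification
\begin{equation}\label{eq:natural}
H^{s,t}(U,M)=\Ext^s_\A(\F,\Sigma^tM^\natural)
=\Ext^s_\A(\Sigma^{1-s}\F,\Sigma^{t-s+1}M^\natural).
\end{equation}

\begin{lem}\label{lem:LZ}
Let $n\geq1$ and $j\geq0$ satisfy $2^j\gamma_n\leq t-s+1$. If
$x\in\Ext^{s,t}$ maps to zero in $H^{s,t}(U,\Phi^jZ_n)$, then
$\varphi_s(x)=0$.
\end{lem}

\begin{proof}
The coaction on the dual basis of $V_n^*$ is
$v_i^*\mapsto\sum_{k\geq i}v_k^*\otimes\xi_{k-i}^{2^i}$. This is
Milnor's formula for the classes $z^{2^i}$ in
$H^*(\mathbb{RP}^\infty)=\F[z]$. So $(\Phi^jV_n^*)^\natural$ is the
subquotient of $\F[z]$ with basis $z^{2^j},\ldots,z^{2^{j+n-1}}$, and it
is unstable.

The module $\St_n$ is a composition factor of
$\bigotimes_{i=1}^{n-1}\wedge^i(V_n)$. Hence $\St_n^*$ is a subquotient
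of a tensor power of $V_n^*$. It follows that
\[
(\Phi^j\St_n^*)^\natural=\Sigma^{2^j\gamma_n}(\Phi^jZ_n)^\natural
\]
is unstable. So is its suspension
$X=\Sigma^{t-s+1}(\Phi^jZ_n)^\natural$.

Let $\iota:\Sigma^{t-s+1}\F\to X$ be the inclusion. By hypothesis and
\eqref{eq:natural}, we have $\iota_*x=0$. The naturality of
\eqref{eq:LZ} gives $\iota\circ\varphi_s(x)=0$. Since $\iota$ is
injective, $\varphi_s(x)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
(1) Let $0\neq x\in\Ext^{s,t}$. Write $x=(\Sq^0)^jx_0$ with $j$ maximal,
where $x_0\in\Ext^{s,t_0}$ and $t=2^jt_0$. We claim that
\[
\alpha(t_0-1)\leq2s-1.
\]
If $t_0$ is odd, this follows from Theorem~B~(1). If $t_0$ is even, then
$x_0$ is not in the image of $\Sq^0$, so $\alpha(t_0/2-1)\leq2s-2$ by
Theorem~A. The claim then follows from \eqref{eq:alpha}.

By Proposition~\ref{prop:St}, we have $H^{s,t_0}(U,Z_{3s})=0$. Since
$\Fr^*$ is natural, $x$ maps to zero in $H^{s,t}(U,\Phi^jZ_{3s})$. The
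number $t_0$ is at least the odd part of $t$, so
\[
t-2^j\gamma_{3s}=2^j(t_0-\gamma_{3s})
\geq3s\cdot2^{3s}-(3s-2)2^{3s}-2\geq s.
\]
Lemma~\ref{lem:LZ} now gives $\varphi_s(x)=0$.

(2) Hung \cite{H2} proved that $\varphi_s\Sq^0=\Sq^0\varphi_s$ for a
linear operator $\Sq^0$ on $(\F\otimes_\A D_s)^*$. Thus the kernel of
$\varphi_s$ is stable under $\Sq^0$. We use induction on $t$, and may
assume that $t\geq3s\cdot2^{5s}$. By (1), we may also assume that the
odd part of $t$ is less than $3s\cdot2^{3s}$. Then $2^{2s}$ divides $t$,
and $\Ext^{s,t}=\Sq^0\,\Ext^{s,t/2}$ by Theorem~A. As $t/2>s$, the
induction hypothesis finishes the proof.
\end{proof}

\begin{rem}
Hung \cite{H3} also asked whether one can take $N(s)=s-2$ in his
conjecture. Our argument gives $2s-3$ and leaves this finer question
open. Likewise, Theorem~C reduces the algebraic conjecture on spherical
classes to finitely many degrees for each $s$, but does not decide it in
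those degrees.
\end{rem}

\end{document}
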